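\documentclass[12pt, oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2cm,top=3cm,right=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=black}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\M}{\mathcal{M}}
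\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Injectivity radius of positively curved three-manifolds]{An asymptotically sharp injectivity radius estimate for positively curved three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the injectivity radius of a positively curved three-sphere can decay with its pinching. First, we prove that a closed, simply connected $3$-manifold with $\sec\leq 1$ and $\Ric\geq 2\delta>0$ has injectivity radius at least $c\sqrt{\delta}$, where $c>0$ is a universal constant. The classical bounds of Burago--Toponogov and Sakai are exponentially small in $1/\delta$. Moreover, the best possible bound is $(4\pi+o(1))\sqrt{\delta}$ as $\delta\to0$, both in this class and in that of $\delta$-pinched metrics, so the Berger spheres are asymptotically extremal. The proof rests on a linear isoperimetric inequality for closed curves in $3$-manifolds of positive Ricci curvature, which we obtain from the heat flow of vector fields.
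\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If a closed Riemannian manifold $M$ satisfies $\sec\leq1$, then only a closed geodesic of length less than $2\pi$ can bring its injectivity radius below $\pi$. Excluding such geodesics, for $M$ simply connected with $0<\delta\leq\sec\leq1$, is the key step in the classical sphere theorems. Klingenberg did so for every $\delta$ in even dimensions \cite{kli59}, and for $\delta>1/4$ in odd dimensions \cite{kli61}. The latter result was extended to $\delta=1/4$ in \cite{cheegergromoll,ks80}, and slightly below this value by Abresch and Meyer \cite{am94}. For smaller $\delta$ short geodesics do occur. The standard example is the \emph{Berger sphere} $\mathbb{S}^3_\delta$, the Hopf bundle over the round $2$-sphere of curvature $1+3\delta$ with geodesic fibers of length $8\pi\sqrt{\delta}/(1+3\delta)$. It satisfies $\delta\leq\sec\leq1$, and
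\begin{equation}\label{eq berger}
\inj(\mathbb{S}^3_\delta)\leq\frac{4\pi\sqrt{\delta}}{1+3\delta},
\end{equation}
which is less than $\pi$ for $\delta<1/9$.

In odd dimensions the problem is therefore to estimate the injectivity radius in terms of $\delta$ (see \cite{am97} for a survey). Klingenberg and Sakai conjectured that a positive bound exists on each fixed manifold \cite{ks86}. When $\pi_2(M)$ is finite this was proved by Fang and Rong \cite{fangrong} and by Petrunin and Tuschmann \cite{pt}, through compactness arguments that yield no rate. It was recently shown to fail on $\mathbb{S}^2\times\mathbb{S}^3$ \cite{ach,gjqt}. In dimension three an explicit bound has been known since 1973. Let $\M(\delta)$ be the class of closed, simply connected Riemannian $3$-manifolds with
\[\sec\leq1\qquad\text{and}\qquad\Ric\geq2\delta>0,\]
which contains all the $\delta$-pinched ones. Burago and Toponogov \cite{bt} bounded the injectivity radius from below on $\M(\delta)$, and Sakai \cite{sakai} refined their estimate. These bounds, which to our knowledge have not been improved, are exponentially small in $1/\delta$, whereas the upper bound \eqref{eq berger} is of order $\sqrt{\delta}$. We close this gap.

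\begin{thmx}[Theorem \ref{theorem order}]\label{theoremA}
There is a universal constant $c>0$ such that $\inj(M)\geq c\sqrt{\delta}$ for all $\delta>0$ and all $M\in\M(\delta)$.
\end{thmx}

Our argument gives no numerical value for $c$. It does give the exact constant in the limit $\delta\to0$.

\begin{thmx}[Theorem \ref{theorem sharp}]\label{theoremB}
Let $i(\delta)$ be the infimum of the injectivity radius on $\M(\delta)$. Then
\[\lim_{\delta\to0}\frac{i(\delta)}{\sqrt{\delta}}=4\pi.\]
The same holds if the infimum is taken over the metrics on $\mathbb{S}^3$ with $\delta\leq\sec\leq1$.
\end{thmx}

Thus the Berger spheres are asymptotically extremal. No symmetry is assumed here, and no diameter bound other than Myers' $\pi/\sqrt{\delta}$.

We take from Burago and Toponogov the idea of spanning a shortest closed geodesic $\gamma$ by a surface of least area and estimating that area from both sides. For the upper estimate we prove the following.

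\begin{thmx}[Theorem \ref{theorem filling}]\label{theoremC}
In a closed, oriented $3$-manifold with $\Ric\geq2\delta>0$, every smooth, null-homologous, simple closed curve of length $L$ bounds an embedded, oriented surface of area at most $\sqrt{\pi/(2\delta)}\,L$.
\end{thmx}

A great circle of a round sphere shows that the factor $\sqrt{\pi/2}\approx1.25$ cannot be replaced by any number less than $1$. The proof adapts to curves the semigroup method that Ledoux used for hypersurfaces \cite{ledoux}. Other relations between filling areas and the Hodge Laplacian can be found in \cite{ls,bc}.

By Theorem \ref{theoremC}, a closed geodesic of length $L=O(\sqrt{\delta})$ has bounded filling area. In Section \ref{section short} we show that this forces the diameter of $M$ to stay bounded as $\delta\to0$. Two sharp estimates then become available. An eigenvalue bound of B\"ar \cite{bar} shows that the filling area is at most $(1+o(1))L/(2\sqrt{\delta})$ (see Proposition \ref{proposition refined}). On the other hand, collapsing theory lets us replace $\gamma$ by a closed orbit of a Killing field, whose least area filling is a disc, and this shows that the filling area is at least $4\pi-o(1)$ (see Proposition \ref{proposition 4pi}). Comparing the two gives Theorem \ref{theoremB}, and Theorem \ref{theoremA} follows from it.

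We do not determine $i(\delta)$ for any fixed $\delta$. In particular, it remains open whether the Berger spheres are exactly extremal among $\delta$-pinched metrics for $\delta\leq1/9$. The method is also confined to dimension three, where the Ricci tensor controls the heat flow of both curves and surfaces.

\section{Preliminaries}\label{section preliminaries}

Here we set the notation, prove a smoothing lemma and state the results on collapsed manifolds and on minimal surfaces that will be used. Manifolds are connected and metrics are smooth. We write $\ell(\gamma)$ for the length of a curve and $B(U,r)$ for the open $r$-neighborhood of a point or set $U$. The letters $c$ and $C$ denote positive constants that may change from line to line. Along a sequence of manifolds they never depend on the index.

Every $M\in\M(\delta)$ is diffeomorphic to $\mathbb{S}^3$ \cite{hamilton}. It satisfies $|\sec|\leq1$, because in dimension three each Ricci curvature is the sum of two sectional curvatures. If $\inj(M)<\pi$, then by Klingenberg's lemma $M$ has a simple closed geodesic of length $2\inj(M)$. We call a sequence of metrics \textit{regular} if, for each $j\geq0$, the norm $|\nabla^j\Rm|$ is uniformly bounded along it. The next lemma allows us to work with regular sequences only.

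\begin{lemma}\label{lemma smoothing}
For each $\eps\in(0,1)$ there are constants $C_j$ with the following property. If $(M,g)\in\M(\delta)$ and $\inj(g)\leq1/2$, then there is a metric $g'$ with $(M,g')\in\M(e^{-\eps}\delta)$, $|\nabla^j\Rm(g')|\leq C_j$ for all $j$, and $\inj(g')\leq e^{\eps}\inj(g)$.
\end{lemma}

\begin{proof}
Run the Ricci flow from $g$ for a short time $\tau=\tau(\eps)$. In dimension three the flow preserves $\Ric\geq2\delta$, and at time $\tau$ one has $\sec\leq1+C\tau$, both by Hamilton's maximum principle \cite{hamilton,hamilton2}. Shi's estimates \cite{shi} bound the derivatives of the curvature. Multiplying by $1+C\tau$, with $\tau$ small, we obtain a metric $g'$ with the required curvature bounds and $e^{-\eps}g\leq g'\leq e^{\eps}g$.

Let $\gamma$ be a closed $g$-geodesic of length $L=2\inj(g)\leq1$, and suppose that $\inj(g')>e^{\eps}L/2$. Then $\gamma$ lies in a normal $g'$-ball around $\gamma(0)$ of radius less than $\pi/2$. The radial contraction of this ball does not increase $g'$-lengths, so $\gamma$ contracts through loops based at $\gamma(0)$ of $g$-length at most $e^{\eps}L<\pi$. Such a homotopy lifts through the exponential map of $g$ at $\gamma(0)$. Hence $\gamma$ lifts to a closed curve, which is absurd for a geodesic.
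\end{proof}

We need three results from the theory of collapse with bounded curvature. The first is the local structure theorem.

\begin{theorem}[{\cite{fukaya}, \cite{gmr}, \cite[Theorem 1.3 and Appendix 1]{cfg}}]\label{theorem local}
There is a universal $r\in(0,1/10)$ such that, if $M$ is a closed $3$-manifold with $|\sec|\leq1$ and $p\in M$, then there are a compact submanifold $U$ and an open set $V$ satisfying:
\begin{enumerate}[(i)]
\item $B(p,4r)\subset U$ and $B(U,2r)\subset V$;
\item $U$ is diffeomorphic to a disc bundle over an infranilmanifold;
\item $V$ has a normal covering whose injectivity radius is at least $r$ at all points over $B(U,r)$.
\end{enumerate}
\end{theorem}

Item (iii) will be used in the following form.
\begin{itemize}
\item[($*$)] A nonconstant loop in $B(U,r)$ that is smooth away from its base point, has geodesic curvature at most $\kappa$, and is shorter than a constant depending only on $\kappa$, is not null-homotopic in $V$.
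\end{itemize}
Indeed, along a lift of such a loop the distance from the initial point is increasing. The second result is the two-dimensional case of the existence of F-structures.

\begin{theorem}[{\cite{cheegergromov}}]\label{theorem surfaces}
Given $K,\rho>0$, the following holds for all sufficiently small $\eta>0$. Let $S$ be an oriented Riemannian surface, possibly disconnected, and let $Q\subset S$ be a compact set with $B(Q,\rho)$ relatively compact. Suppose that on $B(Q,\rho)$ the curvature lies in $[-K,K]$ and the injectivity radius is less than $\eta$. Then $Q$ has an open neighborhood whose components are tori or annuli. The annuli are fibered by circles, and each fiber lies in a ball of radius $\rho$ in which it is freely homotopic to a geodesic loop of length less than $2\eta$.
\end{theorem}

The third describes simply connected manifolds that collapse with bounded diameter.

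\begin{theorem}[{\cite{cfg,rong}, see also \cite{pt}}]\label{theorem torus}
Let $(M_i,g_i)$ be closed, simply connected $n$-manifolds with $|\sec|\leq1$, converging in the Gromov--Hausdorff sense to a compact space of dimension $n-k<n$, and let $\eps>0$. For all large $i$ there are an effective $\mathbb{T}^k$-action on $M_i$ without fixed points, with orbits of diameter less than $\eps$, and an invariant metric $g_i'$ such that $e^{-\eps}g_i\leq g_i'\leq e^{\eps}g_i$ and $|\sec(g_i')|\leq1+\eps$. The sequence $g_i'$ can be taken to be regular.
\end{theorem}

Recall also that every smooth torus action on $\mathbb{S}^3$ is equivalent to a linear one \cite{mostert,orlik}.

Now let $M$ be a closed, oriented $3$-manifold with $H^1(M;\mathbb{R})=0$. We regard a $1$-current of finite mass as a vector-valued measure through its tangent vector, and a $2$-current of finite mass as a vector-valued measure through its normal vector. By Stokes' theorem, the boundary of a $2$-current $\sigma$ is then $\curl\sigma$, and the $1$-cycles are the divergence-free measures. We write $|\sigma|$ for the variation measure and $\|\sigma\|$ for the total mass, so that $\|\gamma\|=\ell(\gamma)$ for a simple closed curve. A vector field $Y$ is identified with the measure $Y\,d\!\vol$. The \textit{filling area} of a $1$-cycle $Z$ is
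\[\Fill(Z):=\inf\{\|\sigma\|\ |\ \curl\sigma=Z\}.\]
It is subadditive and satisfies $\Fill(jZ)=|j|\Fill(Z)$.

Although real coefficients are allowed in this definition, for a null-homologous closed curve $\gamma$ the infimum is attained by an integral current \cite{federer}. In fact, if $\sigma_0$ is an integral filling, then any other filling is $\sigma_0+\nabla f$ for some $f$ of bounded variation, and by the coarea formula its mass is the average over $s\in[0,1]$ of the masses of the integral fillings $\sigma_0+\nabla\lfloor f+s\rfloor$. If $\gamma$ is smooth and simple, an integral minimizer is a compact, embedded, oriented, stable minimal surface $\Sigma$ with $\partial\Sigma=\gamma$, by the regularity theorem of Hardt and Simon \cite{hs}. It has multiplicity one and no closed components, since otherwise subtracting a closed surface would reduce its mass. We call $\Sigma$ a \textit{least area filling} of $\gamma$. When $|\sec|\leq1$, the curvature estimate of Rosenberg, Souam and Toubiana \cite{rst} bounds its second fundamental form by
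\begin{equation}\label{eq curvature estimate}
|\mathrm{II}(x)|\leq\frac{C}{\min\{d_\Sigma(x,\gamma),\pi/2\}},
\end{equation}
with $C$ universal.

\section{Filling area and the heat flow}\label{section heat}

The goal of this section is Theorem \ref{theoremC}, together with a sharper version for manifolds of bounded diameter. Throughout, $M$ is a closed, oriented $3$-manifold with $\Ric\geq2\delta>0$.

Let $p_t$ be the heat semigroup on functions and $P_t$ the heat semigroup of the Hodge Laplacian on $1$-forms, which we identify with vector fields. The operators $P_t$ and $\curl$ are symmetric and commute. By Bochner's formula, $Y_t=P_tY$ satisfies
\begin{equation}\label{eq bochner}
(\partial_t-\Delta)|Y_t|^2=-2|\nabla Y_t|^2-2\Ric(Y_t,Y_t).
\end{equation}
Kato's inequality \cite{hsu} gives, for every vector-valued measure $\sigma$,
\begin{equation}\label{eq kato}
|P_t\sigma|\leq e^{-2\delta t}\,p_t|\sigma|.
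\end{equation}
We will also use the pointwise inequality $|\curl Y|^2\leq2|\nabla Y|^2$.

\begin{lemma}\label{lemma heat}
For every $1$-cycle $Z$ of finite mass and every $t>0$,
\[\|\curl P_tZ\|\leq t^{-1/2}e^{-2\delta t}\|Z\|\qquad\text{and}\qquad\Fill(Z-P_tZ)\leq2\sqrt{t}\,\|Z\|.\]
\end{lemma}

\begin{proof}
Let $Y$ be a smooth vector field. Equation \eqref{eq bochner} applies both to $Y_t=P_tY$ and to $\curl Y_t=P_t\curl Y$. Hence $\Phi:=|Y_t|^2+t|\curl Y_t|^2$ satisfies
\[(\partial_t-\Delta)\Phi\leq-2|\nabla Y_t|^2+|\curl Y_t|^2-4\delta\Phi\leq-4\delta\Phi.\]
By the maximum principle, $|\curl P_tY|\leq t^{-1/2}e^{-2\delta t}\sup|Y|$. Since $\curl P_t$ is symmetric, the first inequality follows by duality.

On divergence-free fields the Hodge Laplacian is $\curl^2$, so
\begin{equation}\label{eq homotopy}
Z-P_tZ=\curl\int_0^t\curl P_sZ\;ds.
\end{equation}
By the first inequality, the integral has mass at most $2\sqrt{t}\,\|Z\|$.
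\end{proof}

\begin{theorem}[Linear isoperimetric inequality]\label{theorem filling}
Let $M$ be a closed, oriented $3$-manifold with $\Ric\geq2\delta>0$. Then every $1$-cycle $Z$ of finite mass satisfies
\[\Fill(Z)\leq\sqrt{\frac{\pi}{2\delta}}\;\|Z\|.\]
In particular, every smooth, null-homologous, simple closed curve of length $L$ bounds an embedded, oriented surface of area at most $\sqrt{\pi/(2\delta)}\,L$.
\end{theorem}

\begin{proof}
Let $t\to\infty$ in \eqref{eq homotopy}. Then $P_tZ\to0$ by \eqref{eq kato}, and by Lemma \ref{lemma heat} the integral converges to a filling of $Z$ of mass at most
\[\|Z\|\int_0^\infty s^{-1/2}e^{-2\delta s}\,ds=\sqrt{\frac{\pi}{2\delta}}\;\|Z\|.\qedhere\]
\end{proof}

If the diameter is small compared with $1/\sqrt{\delta}$, a cycle spreads evenly over $M$ long before it decays. One can then pass to $L^2$ norms at almost no cost, and this improves the constant.

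\begin{proposition}\label{proposition refined}
Given $D,\eps>0$ there is $T=T(D,\eps)$ such that, if $\Ric\geq2\delta>0$ and $\diam(M)\leq D$, then every $1$-cycle $Z$ of finite mass satisfies
\[\Fill(Z)\leq\left(2\sqrt{T}+\frac{1+\eps}{2\sqrt{\delta}}\right)\|Z\|.\]
\end{proposition}

\begin{proof}
Let $k_t$ be the scalar heat kernel. We have $k_{D^2}(x,x)\leq C/\vol(M)$, with $C$ universal \cite{liyau}, and the first positive eigenvalue of the Laplacian is at least $\pi^2/D^2$ \cite{zhongyang}. The eigenfunction expansion of $k_t$ therefore provides $T=T(D,\eps)$ such that
\[\|k_T(x,\cdot)\|_{L^2}^2=k_{2T}(x,x)\leq\frac{(1+\eps)^2}{\vol(M)}\]
for all $x$. By \eqref{eq kato} and Minkowski's inequality, $\|P_TZ\|_{L^2}\leq(1+\eps)\vol(M)^{-1/2}\|Z\|$.

Since $H^1(M;\mathbb{R})=0$, we can write $P_TZ=\curl Y$ with $Y$ divergence-free. The integrated Bochner formula gives
\[\int_M|\curl Y|^2=\int_M\big(|\nabla Y|^2+\Ric(Y,Y)\big)\geq\frac12\int_M|\curl Y|^2+2\delta\int_M|Y|^2,\]
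that is, $\|\curl Y\|_{L^2}\geq2\sqrt{\delta}\,\|Y\|_{L^2}$, which is B\"ar's estimate \cite[Theorem 4.2]{bar}. Therefore
\[\Fill(P_TZ)\leq\vol(M)^{1/2}\|Y\|_{L^2}\leq\frac{1+\eps}{2\sqrt{\delta}}\,\|Z\|,\]
and it remains to add the bound on $\Fill(Z-P_TZ)$ from Lemma \ref{lemma heat}.
\end{proof}

\section{Short geodesics of bounded filling area}\label{section short}

We now turn to least area fillings of very short closed geodesics. Our first step is to show that such a filling cannot be thin everywhere. This does not use the sign of the curvature.

\begin{proposition}\label{proposition concentration}
There are universal constants $a,L_0>0$ with the following property. Let $M$ be a Riemannian $3$-sphere with $|\sec|\leq1$, let $\gamma$ be a simple closed geodesic with $\ell(\gamma)<L_0$, and let $\Sigma$ be a least area filling of $\gamma$. Then $\area(\Sigma\cap B(q,1))\geq a$ for some $q\in M$.
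\end{proposition}

\begin{proof}
Apply Theorem \ref{theorem local} at a point $p\in\gamma$. For $L_0$ small, $\gamma$ lies in $B(p,r/2)$ and is essential in $V$, by ($*$). In particular $U$ is not a ball. Since $\mathbb{S}^3$ is not an infranilmanifold, and all closed surfaces in it are orientable and two-sided, $U$ is a solid torus or a product $\mathbb{T}^2\times[0,1]$. Thus $\pi_1(U)=H_1(U)$, and each component of $M\setminus\inte U$ is bounded by a single torus. Shrinking $U$ slightly, we may assume that $\partial U$ is transverse to $\Sigma$.

By \eqref{eq curvature estimate}, the second fundamental form and the Gaussian curvature of $\Sigma$ are universally bounded outside $B(p,r)$. Let $\eta>0$ be a small universal constant. If $\Sigma$ has injectivity radius at least $\eta$ at some point $q\notin B(p,2r)$, then the intrinsic $\eta$-ball around $q$ has area at least $a:=\eta^2$, and we are done. Assume that there is no such point.

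We can then apply Theorem \ref{theorem surfaces} to $Q=\Sigma\setminus B(p,3r)$, with $\rho=r/4$. As $\Sigma$ has no closed components, $Q$ is covered by disjoint open annuli in $\Sigma$ that are fibered by circles. A fiber that meets $\partial U$ is homotopic, within $B(U,r)$, to a geodesic loop of $\Sigma$ of length less than $2\eta$. This loop has bounded geodesic curvature in $M$, so for $\eta$ small ($*$) shows that the fiber is essential in $V$.

Let $S$ be a component of $\Sigma\setminus\inte U$. It lies in one of the annuli, say $\mathcal{A}$, and in a component $E$ of $M\setminus\inte U$, with boundary torus $T$. We claim that the class $[\partial S]\in H_1(T)=\pi_1(T)$ has trivial image in $\pi_1(V)$. Supposing otherwise, we count in two ways the components of $\partial S$ that are essential in $V$.

Since $[\partial S]\neq0$, the connected surface $S$ does not separate $E$, so some loop in $E$ crosses it exactly once. The map $H_1(T)\to H_1(E)$ is onto, by the Mayer--Vietoris sequence and $H_1(M)=0$. Hence some loop in $T$ has intersection number one with $\partial S$, and $[\partial S]$ is primitive. The components of $\partial S$ that are essential in $T$ are disjoint, hence parallel. Their number is therefore odd, and each represents $\pm[\partial S]$. Thus an odd number of components of $\partial S$ are essential in $V$.

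On the other hand, let $\alpha$ be a component of $\partial S$. The union of the fibers that meet $\alpha$ is a deformation retract of $\mathcal{A}$ contained in $V$, and in it $\alpha$ is either null-homotopic or homotopic to a fiber. So $\alpha$ is essential in $V$ if and only if it is essential in $\mathcal{A}$. But a compact subsurface of an annulus has an even number of essential boundary components. This contradiction proves the claim.

Finally, the surface $\Sigma\cap U$ shows that $[\gamma]$ is the sum of the classes $[\partial S]$ in $H_1(U)=\pi_1(U)$. Hence $\gamma$ is null-homotopic in $V$, a contradiction.
\end{proof}

By Lemma \ref{lemma heat}, the heat flow can barely reduce the mass of a least area filling whose boundary is short. The next proof turns this near equality into an almost parallel vector field. It is a diffused counterpart of the rigidity of stable minimal surfaces in nonnegative Ricci curvature found by Schoen and Yau \cite{sy}, and it needs no control of the surface near its boundary.

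\begin{proposition}\label{proposition diameter}
Let $M_i\in\M(\delta_i)$ be a regular sequence and let $\gamma_i\subset M_i$ be simple closed geodesics with $\ell(\gamma_i)\to0$. If $\Fill(\gamma_i)$ is bounded, then so is $\diam(M_i)$.
\end{proposition}

\begin{proof}
We mostly omit the index $i$. Put $L=\ell(\gamma)$ and $A=\Fill(\gamma)$. Let $\sigma$ be the vector-valued measure of a least area filling, and let $q$ be the point given by Proposition \ref{proposition concentration}. Define
\[v:=\vol B(q,1),\qquad dm:=v^{-1}\,d\!\vol,\qquad u_t:=v\,p_t|\sigma|,\qquad W_t:=v\,P_t\sigma.\]
Since $\curl P_t\sigma=P_t\gamma$, inequality \eqref{eq kato} gives
\begin{equation}\label{eq masses}
|W_t|\leq u_t,\qquad\int_Mu_t\,dm=A,\qquad\int_M|\curl W_t|\,dm\leq L.
\end{equation}
Moreover, for every smooth function $f$, Lemma \ref{lemma heat} gives
\begin{equation}\label{eq almost minimizing}
\int_M|W_t-\nabla f|\,dm\geq\Fill(P_t\gamma)\geq A-2\sqrt{t}\,L.
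\end{equation}
In particular, $\int_M(u_t-|W_t|)\,dm\leq2\sqrt{t}\,L\to0$.

\smallskip
\emph{Step 1: an almost parallel field.} Fix $R>0$. We have $|\sigma|(B(q,1))\geq a$, and $A$ is bounded. The two-sided heat kernel bounds of \cite{liyau} and the Bishop--Gromov inequality thus give
\[c(R)\leq u_t\leq C(R)\qquad\text{on }B(q,R)\times[1/4,2].\]
By regularity, the pullbacks of the metrics to the unit balls of the tangent spaces have uniformly bounded geometry. Interior parabolic estimates on these balls bound all derivatives of $u_t$ and $W_t$ on $B(q,R)\times[1/2,2]$, uniformly in $i$.

Write $F\approx G$ when $F-G$ and all its derivatives tend to zero uniformly on $B(q,R)$, for every $R$, as $i\to\infty$. A ball of radius $s\leq1$ centered in $B(q,R)$ has $m$-measure at least $c(R)s^3$. So a sequence of tensors with bounded derivatives that tends to zero in $L^1(m)$ on these sets also does so uniformly and, by interpolation, with all derivatives. We obtain $u_t^2\approx|W_t|^2$ and $\curl W_t\approx0$, uniformly in $t\in[1/2,2]$ and including time derivatives. Hence $\nu:=W_t/|W_t|$ is defined on $B(q,R)$ for large $i$, and $|W_t|\approx u_t$. The function $u_t$ solves the heat equation, while \eqref{eq bochner} reads
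\[(\partial_t-\Delta)|W_t|=-|W_t|\big(|\nabla\nu|^2+\Ric(\nu,\nu)\big).\]
As $\Ric\geq0$, we conclude that
\begin{equation}\label{eq parallel}
\nabla\nu\approx0\qquad\text{and}\qquad\Ric(\nu,\nu)\approx0.
\end{equation}

From now on we take $t=1$ and drop it from the notation. Put $h:=\langle\nabla u,\nu\rangle$. Taking the curl of $W\approx u\nu$ gives $\nabla u\times\nu\approx0$, which is the first of the relations
\begin{equation}\label{eq h}
\nabla u\approx h\nu,\qquad\nabla h\times\nu\approx0.
\end{equation}
The second follows by taking the curl of the first.

\smallskip
\emph{Step 2: the level surfaces of $u$.} We claim that $h\approx0$. Suppose not. After passing to a subsequence and possibly reversing the orientation of $\gamma$, there are $b,R>0$ and points $x\in B(q,R)$ with $h(x)\geq4b$. By the derivative bounds there are $\tau,b'>0$, independent of $i$, such that the gradient line of $u$ through $x$ meets each level $\lambda\in I:=[u(x)-\tau,u(x)+\tau]$ at a point $x_\lambda\in B(q,R+1)$ with $3b\leq h(x_\lambda)\leq b'$. Let $N_\lambda$ be the component of the surface $\{u=\lambda,\ \nabla u\neq0\}$ through $x_\lambda$, and let $N_\lambda(s)$ be its intrinsic ball of radius $s$ around $x_\lambda$.

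Fix $s$. Along a path in $N_\lambda$ of length at most $s$ starting at $x_\lambda$, and for as long as $h\geq b$, the relations \eqref{eq h} show that the unit normal of $N_\lambda$ is $C^1$-close to $\nu$ and that $h$ varies by $o(1)$. Hence, for $i$ large and all $\lambda\in I$, the ball $N_\lambda(s)$ is relatively compact in $N_\lambda$, and $2b\leq h\leq2b'$ on it. By \eqref{eq parallel} its second fundamental form tends to zero, so its Gaussian curvature is
\begin{equation}\label{eq gauss}
\tfrac12\scal-\Ric(\nu,\nu)+o(1)\geq-o(1).
\end{equation}
Furthermore, a ball of $M$ of definite radius around $x_\lambda$ is swept out by short gradient lines of $u$ issuing from $N_\lambda(1)$, with bounded distortion. Therefore
\begin{equation}\label{eq level area}
\area N_\lambda(1)\geq c\,v,
\end{equation}
with $c$ independent of $i$, $\lambda$ and $s$. There are now two cases.

Suppose first that, for some $s$ and infinitely many $i$, there is $\lambda\in I$ with $N_\lambda=N_\lambda(s)$. Then $N_\lambda$ is a closed surface, so it separates $M$. The gradient lines of $u$ through it sweep out a collar $\mathcal{C}$, on which $u-\lambda$ runs over $[-\tau',\tau']$ and $b\leq h\leq3b'$, where $\tau'>0$ does not depend on $i$. By \eqref{eq level area}, the part of $\mathcal{C}$ where $|u-\lambda|\leq\tau'/2$ has $m$-measure at least some $c>0$. Choose $\kappa>0$, independent of $i$, with $3b'\kappa\leq u$ on $\mathcal{C}$. Let $\phi$ be a smooth function such that $\phi'$ is supported in $(-\tau',\tau')$, takes values in $[0,\kappa]$, and equals $\kappa$ on $[-\tau'/2,\tau'/2]$. Because $N_\lambda$ separates, $f:=\phi(u-\lambda)$ extends from $\mathcal{C}$ to a smooth function on $M$ that is constant on each side of $\mathcal{C}$. On $\mathcal{C}$ we have
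\[|W-\nabla f|=|(u-\phi'h)\nu|+o(1)=u-\phi'h+o(1).\]
Together with \eqref{eq masses}, this gives $\int_M|W-\nabla f|\,dm\leq A-c\kappa b+o(1)$, contradicting \eqref{eq almost minimizing}.

Otherwise, for each $s>1$ and all large $i$, every $N_\lambda$ contains a point $y$ at intrinsic distance $s$ from $x_\lambda$. We use the argument of Calabi and Yau for linear volume growth. The ball $N_\lambda(1)$ lies in the intrinsic annulus of radii $s-1$ and $s+1$ around $y$. So \eqref{eq gauss}, the Bishop--Gromov inequality at $y$ and \eqref{eq level area} give
\[\area N_\lambda(2s+1)\geq\frac{s}{5}\area N_\lambda(1)\geq c\,s\,v\]
for large $i$. On $N_\lambda(2s+1)$ we have $u=u(x_\lambda)\geq c(R+1)$, the lower bound from Step 1, and $|\nabla u|\leq3b'$. By the coarea formula,
\[A=\int_Mu\,dm\geq\frac1v\int_I\int_{N_\lambda(2s+1)}\frac{u}{|\nabla u|}\;d\!\area\,d\lambda\geq c\,s,\]
with $c$ independent of $s$. For $s$ large this contradicts the boundedness of $A$. The claim is proved.

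\smallskip
\emph{Step 3: conclusion.} We now know that $\nabla u\approx0$. Since $u(q)\geq c$, for each $s>1$ and all large $i$ we get
\[A\geq\frac{c}{2}\,m(B(q,2s+1)).\]
If $\diam(M_i)$ were unbounded, infinitely many $M_i$ would contain a point at distance $s$ from $q$. The Bishop--Gromov inequality at that point would give $m(B(q,2s+1))\geq s/6$, which is impossible for $s$ large.
\end{proof}

\section{The injectivity radius estimate}\label{section main}

To prove Theorems \ref{theoremA} and \ref{theoremB} we still need the sharp lower bound for the filling area of a short geodesic. The upper curvature bound controls the area of a minimal disc, but a least area filling could have positive genus. For unknotted orbits of Killing fields this does not happen.

\begin{lemma}\label{lemma orbit}
Let $M$ be a Riemannian $3$-sphere with $\sec\leq\Lambda$, and let $O$ be an unknotted orbit of an isometric circle action on $M$ without fixed points. Then
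\[\Fill(O)\big(4\pi-\Lambda\Fill(O)\big)\leq\ell(O)^2.\]
\end{lemma}

\begin{proof}
Let $X$ generate the action and let $\Sigma$ be a least area filling of $O$, with unit normal $n$. The function $w=\langle X,n\rangle$ solves the Jacobi equation on $\Sigma$ and vanishes on $\partial\Sigma$. It is not identically zero. Otherwise $X$ would be a nowhere vanishing field tangent to $\Sigma$ and to $\partial\Sigma$, whereas $\chi(\Sigma)$ is odd. As $\Sigma$ is stable, $w$ is then a first Dirichlet eigenfunction of the Jacobi operator, so it has no interior zeros.

It follows that the action defines a proper local diffeomorphism $\mathbb{S}^1\times\inte\Sigma\to M\setminus O$, hence a covering. Thus $\mathbb{Z}\times\pi_1(\Sigma)$ injects into $\pi_1(M\setminus O)=\mathbb{Z}$, and $\Sigma$ is a disc. Its curvature is at most $\Lambda$ by the Gauss equation, and the assertion is Bol's isoperimetric inequality for this disc (see \cite[\S2]{bz}).
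\end{proof}

\begin{proposition}\label{proposition 4pi}
Let $(M_i,g_i)$ be Riemannian $3$-spheres with $|\sec|\leq1$ and bounded diameter, and let $\gamma_i\subset M_i$ be simple closed geodesics with $L_i:=\ell(\gamma_i)\to0$. Then $\liminf\Fill(\gamma_i)\geq4\pi$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which the lower limit is attained and $M_i$ converges to a compact space $Y$. The Heintze--Karcher inequality \cite{hk} gives $\vol(M_i)\leq CL_i\to0$, so $k:=3-\dim Y$ is positive. Fix a small $\eps>0$ and take the $\mathbb{T}^k$-actions and the metrics $g_i'$ of Theorem \ref{theorem torus}. Each action is equivalent to a linear one, so $k\in\{1,2\}$. Until the last paragraph of the proof, all metric quantities refer to $g_i'$, and constants may depend on $\eps$. We first show that, along a subsequence, the following holds.
\begin{itemize}
\item[($\dagger$)] There are $\rho>0$, one-dimensional orbits $O_i$ and bounded numbers $s_i$ such that $\gamma_i\subset B(O_i,s_i)$ and every geodesic normal to $O_i$ minimizes the distance from $O_i$ up to length $s_i+\rho$.
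\end{itemize}

If $k=2$, the orbit space is an interval whose endpoints are the two one-dimensional orbits. For $\eps$ small and $i$ large, its length $l_i$ is at least $\diam(Y)/2$. A geodesic normal to either of these orbits minimizes until it reaches the other. So ($\dagger$) holds with $O_i$ the one closer to $\gamma_i$, $s_i=2l_i/3$ and $\rho=\diam(Y)/6$.

If $k=1$, the quotient $B_i=M_i/\mathbb{S}^1$ is a $2$-orbifold with curvature at least $-2$, whose Gromov--Hausdorff distance from $Y$ is $O(\eps)+o(1)$. Since $\dim Y=2$, the continuity of volume under a lower curvature bound \cite{bgp} gives $\area(B_i)\geq c$, provided $\eps$ is small. Let $X$ be the generator of period one, and put $\psi=(|X|^2+|\nabla X|^2)^{1/2}$ and $\mu=\max\psi$. The identity $\nabla^2X=R(\cdot,X)$ for Killing fields gives $|\nabla\psi|\leq C\psi$, hence $\psi\geq c\mu$. Because $\nabla X$ is skew-symmetric, $|\nabla|X||^2\leq|\nabla X|^2/2$, so Bochner's formula yields
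\[\Delta|X|\geq\frac{|\nabla X|^2}{2|X|}-4|X|.\]
Integrating, we find $\int\psi^2/|X|\leq9\int|X|\leq9\mu\vol(M_i)$. An orbit on which $|X|$ is least is a closed geodesic, so $\vol(M_i)\leq C\min|X|$, again by \cite{hk}. Therefore
\[c\leq\area(B_i)=\int_{M_i}\frac{1}{|X|}\leq\frac{C\vol(M_i)}{\mu}\leq\frac{C\min|X|}{\mu},\]
that is,
\begin{equation}\label{eq harnack}
\max\big(|X|+|\nabla X|\big)\leq C\min|X|.
\end{equation}
By O'Neill's formula, \eqref{eq harnack} and the regularity of $g_i'$, the curvature of $B_i$ and all its derivatives are bounded. As their areas are bounded below, the $B_i$ subconverge smoothly to an orbifold \cite[\S4]{kl}. The projections of the $\gamma_i$ subconverge to a point of it. Let $O_i$ be the orbit over the corresponding point of $B_i$. The geodesics of $B_i$ issuing from that point minimize up to a definite length $2\rho$, so ($\dagger$) holds with $s_i=\rho$.

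We now move $\gamma_i$ onto $O_i$. Let $d$ be the distance from $O_i$. Given $x\in B(O_i,s_i)\setminus O_i$, let $y$ be the point at distance $\rho$ beyond $x$ on the normal geodesic through $x$. Then $d\geq d(y)-\operatorname{dist}(y,\cdot)$, with equality at $x$, so the Hessian comparison theorem gives $\Hess d\geq-C$ at $x$. Hence the homotopy that moves each point toward $O_i$ at unit speed, until it arrives, stretches lengths by a bounded factor. Applied to $\gamma_i$, it provides $j_i\in\mathbb{Z}$ such that
\begin{equation}\label{eq orbit}
\Fill(\gamma_i-j_iO_i)\leq CL_i\qquad\text{and}\qquad|j_i|\,\ell(O_i)\leq CL_i.
\end{equation}

We may assume that $O_i$ is one of the two coordinate circles of the linear action. This is automatic unless $k=1$ and $O_i$ is a principal orbit. In that case, join $O_i$ to a coordinate circle by a path of bounded length. By \eqref{eq harnack}, the orbits through this path form a cylinder of area at most $C\ell(O_i)$, which ends in a multiple of the coordinate circle of total length at most $C\ell(O_i)$. So \eqref{eq orbit} persists after the replacement.

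Thus $O_i$ is an unknotted orbit of a circle subgroup without fixed points, and Lemma \ref{lemma orbit} applies with $\Lambda=1+\eps$. Proposition \ref{proposition concentration}, applied to $g_i$, shows that $\Fill(\gamma_i)\geq e^{-\eps}a$. By \eqref{eq orbit} it follows that $|j_i|\Fill(O_i)\geq c$ for large $i$. In particular $j_i\neq0$ and $\ell(O_i)\to0$. If $\Lambda\Fill(O_i)\leq2\pi$, then Lemma \ref{lemma orbit} gives $|j_i|\Fill(O_i)\leq|j_i|\ell(O_i)^2/(2\pi)\leq CL_i^2$, which is false for large $i$. So $\Lambda\Fill(O_i)>2\pi$, and the same lemma gives
\[4\pi-\Lambda\Fill(O_i)\leq\frac{\Lambda\,\ell(O_i)^2}{2\pi}\longrightarrow0.\]

By \eqref{eq orbit}, the filling areas of the $\gamma_i$ with respect to $g_i'$ have lower limit at least $4\pi/(1+\eps)$. With respect to $g_i$ the lower limit is then at least $4\pi e^{-\eps}/(1+\eps)$, and we let $\eps\to0$.
\end{proof}

The two sharp estimates for the filling area now combine into Theorem \ref{theoremB}.

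\begin{theorem}[Asymptotically sharp estimate]\label{theorem sharp}
Let $i(\delta)$ be the infimum of the injectivity radius on $\M(\delta)$. Then
\[\lim_{\delta\to0}\frac{i(\delta)}{\sqrt{\delta}}=4\pi.\]
The same holds if the infimum is taken over the metrics on $\mathbb{S}^3$ with $\delta\leq\sec\leq1$.
\end{theorem}

\begin{proof}
The Berger sphere $\mathbb{S}^3_\delta$ belongs to both classes, so \eqref{eq berger} bounds both upper limits by $4\pi$. Since the second class is contained in the first, it suffices to prove that $\liminf i(\delta)/\sqrt{\delta}\geq4\pi$.

If this fails, there are $\beta<4\pi$, a sequence $\delta_i\to0$ and manifolds $M_i\in\M(\delta_i)$ with $\inj(M_i)\leq\beta\sqrt{\delta_i}$. By Lemma \ref{lemma smoothing}, after increasing $\beta$ slightly we may assume that the sequence is regular. Let $\gamma_i$ be a simple closed geodesic of length
\[L_i=2\inj(M_i)\leq2\beta\sqrt{\delta_i}.\]
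Theorem \ref{theorem filling} gives $\Fill(\gamma_i)\leq\beta\sqrt{2\pi}$, so by Proposition \ref{proposition diameter} there is $D$ with $\diam(M_i)\leq D$ for all $i$. Given $\eps>0$, Propositions \ref{proposition 4pi} and \ref{proposition refined} yield
\[4\pi\leq\liminf_{i\to\infty}\Fill(\gamma_i)\leq\limsup_{i\to\infty}\left(2\sqrt{T(D,\eps)}+\frac{1+\eps}{2\sqrt{\delta_i}}\right)L_i\leq(1+\eps)\beta.\]
For $\eps$ small this is a contradiction.
\end{proof}

\begin{theorem}\label{theorem order}
There is a universal constant $c>0$ such that $\inj(M)\geq c\sqrt{\delta}$ for all $\delta>0$ and all $M\in\M(\delta)$.
\end{theorem}

\begin{proof}
By Theorem \ref{theorem sharp} there is $\delta_0\in(0,1)$ such that $i(\delta)\geq\sqrt{\delta}$ for $\delta\leq\delta_0$. If $\delta_0<\delta\leq1$, then $\M(\delta)\subset\M(\delta_0)$, so $i(\delta)\geq\sqrt{\delta_0}\geq\sqrt{\delta_0}\sqrt{\delta}$. For $\delta>1$ the class $\M(\delta)$ is empty. Hence we can take $c=\sqrt{\delta_0}$.
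\end{proof}

\end{document}
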